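\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}{Claim}[section]
\numberwithin{equation}{section}

\def\Ric{\mathrm{Ric}}
\def\Rm{\mathrm{Rm}}
\def\Vol{\mathrm{Vol}}
\def\dist{\mathrm{dist}}
\def\R{\mathbb{R}}
\def\e{\varepsilon}

\begin{document}

\title{Uniqueness of ancient pancakes for the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E20, 53C20}
\keywords{ancient solution, collapsing, uniqueness, non-negative curvature}

\begin{abstract}
Bourni, Buttsworth, Lafuente and Langford constructed a collapsed ancient Ricci flow on $\mathbb S^n$, $n\geq3$, which has $O(2)\times O(n-1)$ symmetry and resembles a thin pancake far back in time. We prove that it is the only pancake with this symmetry. This follows from a more general result: an $O(2)$-invariant pancake of any shape is determined by the asymptotic position of its edge. The proof applies a space-time weight to a harmonic map heat flow between two solutions.
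\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g(t))$, $t\in(-\infty,T)$, be an ancient Ricci flow with nonnegative curvature operator on a closed manifold. This paper concerns the uniqueness of such flows when they collapse as $t\to-\infty$. The basic example is the King--Rosenau solution, a long cylinder closed up by two cigars. For surfaces, Daskalopoulos, Hamilton and Sesum gave a complete answer.

\begin{thm}[\cite{DHS}]\label{thm:DHS}
Up to parabolic rescaling, time translation and diffeomorphisms, the only ancient Ricci flows on $\mathbb S^2$ are the shrinking round sphere and the King--Rosenau solution.
\end{thm}

In higher dimensions, the theory is best developed for noncollapsed flows. Brendle, Daskalopoulos and Sesum \cite{BDS} classified the compact ones in dimension three; see \cite{BDNS,BL} for higher dimensions. These works start from a cylindrical asymptotic soliton, which is not available for the flows considered here.

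A counterpart of the King--Rosenau solution on $\mathbb S^n$, $n\geq3$, was found by Bourni, Buttsworth, Lafuente and Langford \cite{BBLL}. It has positive curvature operator and is invariant under $O(2)\times O(n-1)$. For $t\ll0$ it resembles the product of a circle of bounded length with a disc of radius comparable to $|t|$, closed up along the edge by $\R^{n-2}\times\mathrm{cigar}$. The corresponding mean curvature flow is unique in its symmetry class, by Bourni, Langford and Tinaglia \cite{BLT}. Their proof compares two hypersurfaces in a common ambient space. To our knowledge, uniqueness of the Ricci flow example has remained open in every dimension $n\geq3$.

We fix some terminology. Let $O(2)$ act on $M=\mathbb S^n\subset\R^2\times\R^{n-1}$ through the first factor, and call its fixed set $\Gamma$ the \emph{edge}. An invariant metric has the form
\[
g=h+\varphi^2d\vartheta^2,\qquad \vartheta\in\R/2\pi\mathbb Z,
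\]
where $h$ is a metric on the disc $\Sigma=M/O(2)$ and $\varphi$ vanishes exactly on $\partial\Sigma=\Gamma$. A \emph{pancake} is an invariant Ricci flow on $M$ with nonnegative curvature operator, defined on a maximal interval $(-\infty,T)$, such that
\begin{equation}\label{eqn:pancake}
\sup_{M\times(-\infty,T)}\varphi<+\infty,\qquad \liminf_{t\to-\infty}|t|^{1-n}\,\Vol(M,g(t))>0.
\end{equation}
We always rescale so that $\sup\varphi=2$, and we call $d(q,t):=\dist_{g(t)}(q,\Gamma)$ the \emph{depth} of $q$. Let $\Sigma_0\subset\Sigma$ be the set of points whose depth tends to infinity as $t\to-\infty$. We will see that $h(t)$ converges on $\Sigma_0$ to the flat metric of $\R^{n-1}$. A choice of Euclidean coordinates $\xi:\Sigma_0\to\R^{n-1}$ is called a \emph{marking}. It turns the depth into a function $d(\xi,t)$, which records the position of the edge. Our main result says that the asymptotics of this function determine the flow.

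\begin{thm}\label{thm:main}
Let $g(t)$ and $\bar g(t)$ be marked pancakes on $\mathbb S^n$, $n\geq3$. Suppose that
\[
d(\xi,t)-\bar d(\xi,t)\to0\quad\text{uniformly as}\quad\max\{d(\xi,t),\bar d(\xi,t)\}\to+\infty.
\]
Then $T=\bar T$, and there is a diffeomorphism $F$ with $F^*\bar g(t)=g(t)$ for all $t$.
\end{thm}

\begin{rem}
No rate of convergence is required, and the edge may have any shape, with or without corners. Time translation shows that a bounded difference $d-\bar d$ would not suffice. We do assume the $O(2)$ symmetry, and we do not determine which functions $d$ occur.
\end{rem}

As an application, we settle the uniqueness question above. Call a pancake \emph{asymptotically round} if there is $q_0\in\Sigma$ with
\begin{equation}\label{eqn:round}
\e(t):=\max_{q\in\Sigma}\big(d(q,t)+\dist_{h(t)}(q,q_0)\big)-d(q_0,t)\to0\quad\text{as }t\to-\infty.
\end{equation}
If the pancake is also $O(n-1)$-invariant, then $\e\equiv0$ with $q_0$ the center of $\Sigma$.

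\begin{thm}\label{thm:round}
Let $n\geq3$. Up to parabolic rescaling, time translation and diffeomorphisms, there is at most one asymptotically round pancake on $\mathbb S^n$. In particular, the solution of \cite{BBLL} is the only $O(2)\times O(n-1)$-invariant pancake.
\end{thm}

\begin{rem}
The volume condition in \eqref{eqn:pancake} cannot be dropped. Fateev's sausage \cite{Fateev} on $\mathbb S^3$ is $O(2)\times O(2)$-invariant and has bounded orbits, but its volume is of order $|t|$.
\end{rem}

Our approach is related to the work of Chan and Lee \cite{ChanLee}. They use the distance to the totally geodesic fixed set of a symmetry as an exhaustion adapted to the flow. Its exponential serves as a weight, and they control volume through total scalar curvature and Petrunin's estimate \cite{Petrunin}. Our weight is similar: the distance to the edge $\Gamma$ gives a positive function $\Phi$ with $(\partial_t-\Delta)\Phi\geq2\gamma\Phi$. Following them, we control volume through total scalar curvature, which locates a round edge up to an error $o(1)$.

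The weight is used to control a harmonic map heat flow from $g(t)$ to $\bar g(t+a)$. Such a flow preserves $1$-Lipschitz maps \cite{BamlerBrendle}; Flower, Lee and Schulze \cite{FLS} used this, with a comparison of volumes, to prove uniqueness from singular initial data. For ancient flows there are no initial data, and a small error in the Lipschitz constant is amplified over a long time. The new point is that for $a>0$ the map strictly contracts the circles near the edge. This removes the amplification, and the error then decays exponentially. We can therefore start with a large shift $a$ and decrease it, in the spirit of the sliding method \cite{BN}.

\section{Backward limits and a space-time weight}\label{sec:weight}

This section describes a single pancake for $t\ll0$. We write $m=n-1$, $\Box=\partial_t-\Delta_{g(t)}$, and $R$ for the scalar curvature. All estimates are for $t\leq t_*$, where $t_*$ is very negative and may be decreased as we proceed. Positive constants $C,c$ depend on the flow. Functions on $\Sigma$ are regarded as invariant functions on $M$.

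The fixed set of a reflection in $O(2)$ is called a \emph{mirror}. It is a totally geodesic copy of the double of $(\Sigma,h)$. Thus $h$ has nonnegative curvature and totally geodesic boundary, and $d$ is concave on $\Sigma$ \cite{CheegerGromoll}. We denote by $X$ a unit normal to a mirror; off $\Gamma$ it is $\pm\varphi^{-1}\partial_\vartheta$. Since $K(e,X)=-\varphi^{-1}\nabla_h^2\varphi(e,e)$ for unit $e\perp X$, the function $\varphi$ is concave on $\Sigma$ too. Moreover $\partial_t\varphi\leq0$, and
\begin{equation}\label{eqn:basic}
\Ric|_{T\Sigma}=\Ric_h-\varphi^{-1}\nabla^2_h\varphi,\quad R=R_h-2\varphi^{-1}\Delta_h\varphi,\quad\Box\varphi^2=-4|\nabla\varphi|^2.
\end{equation}
As $|\nabla\varphi|=1$ on $\Gamma$, the volume $V$ and the total scalar curvature $W$ of $M$ satisfy
\begin{equation}\label{eqn:VW}
-V'=W=4\pi|\Gamma|+2\pi\int_\Sigma R_h\,\varphi\,d\mathrm{vol}_h.
\end{equation}
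We will use Petrunin's estimate \cite{Petrunin} in the following form: a closed $k$-manifold with $\sec\geq0$ has $\int R\leq C(k)\,\mathrm{diam}^{k-2}$.

\subsection{The flat limit}

\begin{lma}\label{lma:rough}
The following hold.
\begin{enumerate}
\item[(i)] $|\nabla^k\Rm|\leq C_k$, $\mathrm{inj}\geq c$, and $c|t|\leq\max d\leq\mathrm{diam}\,M\leq C|t|$.
\item[(ii)] $\partial_td\geq-C$, and $\partial_td\leq-\frac14$ where $d\geq4$, as Dini derivatives.
\item[(iii)] $|\nabla^k\Rm|\leq C_kd^{-2-k}$ where $d\geq1$.
\end{enumerate}
\end{lma}

\begin{proof}
Hamilton's Harnack inequality \cite{Hamilton93} gives $\partial_tR\geq0$, so the curvature is bounded. Shi's estimates and the distance distortion estimate (see \cite{Hamilton95}) give the derivative bounds, the diameter bound and $\partial_td\geq-C$. By \eqref{eqn:pancake} we have $|\Sigma|\geq c|t|^m$. Volume comparison on the double then yields
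\begin{equation}\label{eqn:noncollapse}
|B_h(q,s)|\geq cs^m\quad\text{for }s\leq\mathrm{diam}\,\Sigma.
\end{equation}
By \eqref{eqn:VW} and Petrunin's estimate, $|\Gamma|\leq C|t|^{m-1}$. Since $|\Sigma|\leq|\Gamma|\max d$, we get $\max d\geq c|t|$. If $d(q,t)\leq\frac12\max d$, a shortest geodesic $\sigma$ from $q$ to a deepest point has length at least $c|t|$, and concavity gives
\begin{equation}\label{eqn:cone}
d(\sigma(s),t)\geq d(q,t)+cs.
\end{equation}

Now consider a shortest geodesic from $\Gamma$ to $q$. Along it, $\varphi(0)=0$, $\varphi'(0)=1$ and $-C\leq\varphi''\leq0$. Hence $\varphi'(d)\leq2/d$, and \eqref{eqn:basic} implies
\[
\partial_td\leq\int_0^d\frac{\varphi''}{\varphi}\leq\frac12\big(\varphi'(d)-1\big)\leq\frac1d-\frac12 .
\]
This proves (ii). The same bounds on $\varphi$, with the minimum principle for concave functions, give $\varphi\geq c\min\{d,1\}$. By \eqref{eqn:noncollapse} and \eqref{eqn:cone}, unit balls in $M$ have volume at least $c$. This bounds the injectivity radius.

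For (iii) we pass to a cover, as Lai did for steady solitons \cite{Lai}. Let $s=d(q,t)/2$. In $(\Sigma\setminus\Gamma)\times\R$, the ball of radius $s$ about $(q,0)$ is relatively compact and contains $B_h(q,s/2)\times(-s/4,s/4)$. So its volume is at least $cs^n$. For an ancient flow with nonnegative curvature operator, complete or not, this implies $R(q,t)\leq Cs^{-2}$ by \cite[Corollary 11.6]{Perelman}. Shi's local estimates give the rest.
\end{proof}

\begin{lma}\label{lma:flat}
As $t\to-\infty$, the metric $g(t)$ increases on $\Sigma_0\times\mathbb S^1$ to $g_{-\infty}=h_{-\infty}+4d\vartheta^2$, where $(\Sigma_0,h_{-\infty})$ is isometric to $\R^m$. On $\{d\geq4\}$,
\begin{equation}\label{eqn:poly}
|g-g_{-\infty}|\leq Cd^{-1},\qquad|\nabla^2\xi|\leq Cd^{-2}.
\end{equation}
For each $D$ there is $c(D)>0$ such that, for all sufficiently negative $t$,
\begin{equation}\label{eqn:near}
2-\varphi\geq c(D)\quad\text{and}\quad|\nabla\varphi|\geq c(D)\quad\text{on }\{d\leq D\}.
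\end{equation}
\end{lma}

\begin{proof}
By Lemma~\ref{lma:rough}(ii), $\Sigma_0$ is the increasing union of the convex sets $\{d(\cdot,t)>4\}$. Integrating (iii) backward in time gives \eqref{eqn:poly} and smooth convergence to a flat metric $h_{-\infty}+\varphi_{-\infty}^2d\vartheta^2$. Since $h_{-\infty}\geq h(t)$, any $h_{-\infty}$-ball lies in the compact set $\{d(\cdot,t)\geq4\}$ for some $t$. So $h_{-\infty}$ is complete. It is flat and has Euclidean volume growth by \eqref{eqn:noncollapse}, hence it is Euclidean. The positive concave function $\varphi_{-\infty}$ is constant.

Along the geodesic in \eqref{eqn:cone}, of length $\ell\geq c|t|$, concavity gives $\varphi(\sigma(\sqrt\ell))\geq(1-\ell^{-1/2})\varphi(q)$. Letting $t\to-\infty$ and using $\partial_t\varphi\leq0$, we find $\varphi\leq\varphi_{-\infty}$ everywhere. Therefore $\varphi_{-\infty}=2$.

The function $4-\varphi^2$ is a nonnegative supersolution of the heat equation, equals $4$ on $\Gamma$, and has bounded gradient. The weak Harnack inequality and Lemma~\ref{lma:rough}(i) give the first bound in \eqref{eqn:near}. By \eqref{eqn:cone} and \eqref{eqn:poly}, $\varphi$ increases by at least $c(D)/2$ within a distance $C(D)$ of any point of $\{d\leq D\}$. Concavity gives the second bound.
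\end{proof}

Note that $d(\xi,t)$ is $1$-Lipschitz in $\xi$, because $h(t)\leq h_{-\infty}$.

\subsection{The weight}

We first replace the depth by a smooth function. Fix $t_*$ for the moment and let
\[
\tau(\xi):=\sup\{t\leq t_*:d(\xi,t)\geq4\}.
\]
By Lemma~\ref{lma:rough}(ii), $\tau$ is $4$-Lipschitz, and $4+\frac14(\tau-t)\leq d\leq C(1+\tau-t)$ for $t\leq\tau$. Mollifying at a large fixed scale, we obtain $\tilde\tau$ with $|\tilde\tau-\tau|\leq C$, with Euclidean gradient at most $4$, and with Euclidean Hessian of norm at most $1/(16m)$. This function is not changed when $t_*$ is later decreased. Put $u:=\tilde\tau-t$. Then $d\leq C(1+u_+)$, and by \eqref{eqn:poly} there is $D_*>0$ such that
\begin{equation}\label{eqn:u}
d\geq u/5\quad\text{and}\quad|\Delta\tilde\tau|\leq\tfrac14\quad\text{on }\{u\geq D_*\}.
\end{equation}

\begin{lma}\label{lma:weight}
There is a smooth invariant function $w\geq1$ on $M\times(-\infty,t_*]$ with $cd\leq w\leq C(1+d)$, $|\nabla w|\leq C$ and $\Box w\leq-c$. Consequently, for every small $\delta>0$ there is $\gamma>0$ such that
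\begin{equation}\label{eqn:weight}
\Phi:=e^{-\delta w}\quad\text{satisfies}\quad\Box\Phi\geq2\gamma\Phi.
\end{equation}
\end{lma}

\begin{proof}
Let $\chi$ be smooth and convex, with $\chi=D_*+1$ on $(-\infty,D_*]$ and $\chi(s)=s$ for $s\geq D_*+2$. Extend $\chi(u)$ to $M$ by a constant and set $w:=\chi(u)+\varphi^2$. By \eqref{eqn:basic} and \eqref{eqn:u},
\[
\Box w\leq-\tfrac34\chi'(u)-4|\nabla\varphi|^2.
\]
The depth is bounded where $\chi'(u)<1$, so \eqref{eqn:near} gives $\Box w\leq-c$. Finally $\Box\Phi\geq\delta(c-C\delta)\Phi$.
\end{proof}

\begin{lma}\label{lma:exp}
There is $\delta_1>0$ such that, on $\{d\geq4\}$,
\[
|\Rm|+|g-g_{-\infty}|+|\nabla^2\xi|+|\nabla\varphi|\leq Ce^{-\delta_1d}.
\]
\end{lma}

\begin{proof}
Nonnegative sectional curvature gives $\Ric\leq\frac12Rg$, so $\Box R\leq R^2\leq Cw^{-2}R$. For $D$ large, the functions $\Phi$, $e^{-\gamma t}\Phi$ and $1/w$ are supersolutions of $\Box-Cw^{-2}$ on $\{w\geq D\}$. Choose $A$ with $R\leq A\Phi$ on $\{w\leq D\}$. Given $\e>0$, the quadratic decay provides $A_\e$ with $R\leq\e/w+A_\e\Phi$ everywhere. The maximum principle, started at time $s$, gives
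\[
R\leq A\Phi+\e/w+A_\e e^{-\gamma(t-s)}\Phi .
\]
Letting $s\to-\infty$ and then $\e\to0$, we get $R\leq A\Phi$. Shi's estimates give the same decay for $\nabla\Rm$, and we integrate in time as before.
\end{proof}

\subsection{Limits near the edge}

Let $t_i\to-\infty$ and let $d(q_i,t_i)$ be bounded. By Lemma~\ref{lma:rough}, a subsequence of $(M,g(t_i+t),q_i)$ converges equivariantly to a complete eternal flow $M_\infty$ with bounded curvature. We call it an \emph{edge limit}. Its depth function is unbounded by \eqref{eqn:cone}.

\begin{lma}\label{lma:limit}
An edge limit has a splitting $TM_\infty=E\oplus E^\perp$, parallel in space and time, such that $E^\perp$ is flat and all planes in $E$ have positive curvature. The vectors $X$, and all shortest geodesics to the edge, are tangent to $E$.
\end{lma}

\begin{proof}
By Hamilton's strong maximum principle \cite{Hamilton86}, the de Rham decomposition of the universal cover is independent of time, and the image of $\Rm$ is the holonomy algebra $\mathfrak h$. The Killing field $\partial_\vartheta$ is a sum of Killing fields on the factors. At a point of the edge it vanishes and its derivative has rank two. So it belongs to a single factor $N$, and the depth is a function on $N$. Since $\varphi$ is bounded, $N$ is not Euclidean. Since $R\to0$ as $d\to\infty$, the other factors are flat and $N$ is not symmetric.

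By the Berger--Simons theorem \cite{Simons}, the holonomy group of $N$ is transitive on the unit sphere. So if $e,e'\in TN$ are orthonormal, then $e\wedge e'$ is not in $\mathfrak h^\perp=\ker\Rm$, and $K(e,e')>0$. Take $E=TN$.
\end{proof}

\begin{cor}\label{cor:pinch}
For each $\e>0$ there is $\kappa>0$ such that, for all sufficiently negative $t$, every unit vector $e\perp X$ with $\Ric(e,e)\geq\e$ has $K(e,X)\geq\kappa$.
\end{cor}

\begin{proof}
Such a vector lies at bounded depth. A failure of the statement would give, in an edge limit, a vector $e\perp X$ with $K(e,X)=0$ and nonzero component in $E$. This contradicts Lemma~\ref{lma:limit}.
\end{proof}

\section{Almost contracting maps between pancakes}

Throughout this section, $g$ and $\bar g$ are marked pancakes, and bars indicate objects belonging to $\bar g$. The markings identify $\Sigma_0$ with $\bar\Sigma_0$. We write $|dF|$ for the operator norm. Our goal is the following comparison result on a finite time interval.

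\begin{prop}\label{prop:compare}
Given $a_0\in(0,1]$ and $D_0\geq5$, there are $S,\gamma>0$ and $t_*$ with the following property. Let $t_0+S\leq t_1$ and $t_1,t_1+b\leq t_*$. Suppose that for $t\in[t_0,t_1]$,
\begin{equation}\label{eqn:close}
|d(\xi,t)-\bar d(\xi,t+b)|\leq\frac{a_0}{16}\quad\text{whenever}\quad\max\{d(\xi,t),\bar d(\xi,t+b)\}\geq D_0 .
\end{equation}
Then there is a smooth map $F:(M,g(t_1))\to(M,\bar g(t_1+b+a_0))$ of degree $\pm1$ with
\[
|dF|^2\leq1+e^{-\gamma(t_1-t_0-S)}.
\]
\end{prop}

The estimates of Section~\ref{sec:weight} are uniform for times below $t_*$. We may therefore write $\bar g(t)$ in place of $\bar g(t+b)$, and no constant will depend on $b$.

\subsection{Evolution equations}

Let $a(t)$ be smooth and nonincreasing, and let
\[
F_t:(M,g(t))\to(M,\bar g(t+a(t)))
\]
solve the harmonic map heat flow. The solution continues as long as $|dF|$ is bounded, and it stays equivariant if it is so initially. Let $\lambda_1\geq\dots\geq\lambda_n$ be the singular values of $dF$, with singular directions $e_k$ and $\bar e_k$. By Bochner's formula (compare \cite{BamlerBrendle,FLS}), the tensor $\alpha:=g-F^*\bar g$ satisfies, in Uhlenbeck's moving frames,
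\begin{equation}\label{eqn:alpha}
(\Box\alpha)(e,e)=2|\nabla dF(e)|^2+2\sum_k(1-\lambda_k^2)\,\overline{\Rm}(\hat e,\bar e_k,\bar e_k,\hat e)+2a'\,\overline{\Ric}(\hat e,\hat e),
\end{equation}
where $\hat e=dF(e)$. Thus $Q:=\lambda_1^2-1$ satisfies, in the barrier sense,
\begin{equation}\label{eqn:Q}
\Box Q\leq2\lambda_1^2\Big(\sum_{k\geq2}(\lambda_k^2-1)\bar K(\bar e_1,\bar e_k)+|a'|\,\bar R\circ F\Big).
\end{equation}

An equivariant map sends each mirror to the corresponding mirror. So $X$ is a singular direction, paired with $\bar X$. We denote its singular value by $\lambda_\vartheta$; off the edge, $\lambda_\vartheta=\bar\varphi\circ F/\varphi$.

For a function $f$ on the target, the chain rule gives
\begin{equation}\label{eqn:chain}
\Box(f\circ F)=\bar\Box f+a'\partial_tf+\sum_k(1-\lambda_k^2)\nabla^2f(\bar e_k,\bar e_k).
\end{equation}
We apply this to $f=\bar\varphi^2$, whose Hessian is
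\[
2\,d\bar\varphi\otimes d\bar\varphi+2|\nabla\bar\varphi|^2\bar X\otimes\bar X+2\bar\varphi\nabla^2_{\bar h}\bar\varphi .
\]
The first two terms are nonnegative and contribute at most $4|\nabla\bar\varphi|^2$, which cancels $\bar\Box\bar\varphi^2$. The last term lies between $-C\bar R\bar g$ and $0$. Hence
\begin{equation}\label{eqn:phiF}
\Box(\bar\varphi^2\circ F)\leq C(Q_++|a'|)\,\bar R\circ F.
\end{equation}

\subsection{Collapsing a neighborhood of the edge}

The initial map will be built from the following contraction.

\begin{lma}\label{lma:Theta}
There is $a_*>0$ such that for all sufficiently negative $s$ there is a $1$-Lipschitz map $\Theta:(\Sigma,\bar h(s))\to(\Sigma,\bar h(s+a_*))$ with these properties.
\begin{enumerate}
\item[(i)] $\Theta$ maps $\{\bar d(\cdot,s)\leq4\}$ into $\Gamma$, and $\bar\varphi(\Theta(q),s+a_*)\leq\bar\varphi(q,s)$.
\item[(ii)] $\Theta$ is a smooth embedding on $\Theta^{-1}(\Sigma\setminus\Gamma)$.
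\item[(iii)] $|\bar\xi\circ\Theta-\bar\xi|\leq Ce^{-\delta_1\bar d(\cdot,s)}$ where $\bar d(\cdot,s)\geq C$.
\end{enumerate}
\end{lma}

\begin{proof}
For $t\in[s,s+a_*]$, move each point with velocity $-\frac12\nabla\bar\varphi(\cdot,t)$ until it reaches $\Gamma$, and keep it fixed afterwards. Before that moment, a transported vector $e$ satisfies
\[
\frac{d}{dt}|e|^2=-2\Ric_{\bar h}(e,e)+\Big(\frac2{\bar\varphi}-1\Big)\nabla^2_{\bar h}\bar\varphi(e,e)\leq0 .
\]
The trajectories meet $\Gamma$ orthogonally, so stopping replaces $e$ by its orthogonal projection to $T\Gamma$. After that, $\bar h$ only decreases. Hence $\Theta$ is $1$-Lipschitz.

Along a trajectory, $\frac d{dt}\bar\varphi\leq-\frac12|\nabla\bar\varphi|^2$. By Lemma~\ref{lma:flat}, a trajectory starting in $\{\bar d\leq4\}$ keeps $\bar\varphi\leq2-c$. So it stays at bounded depth, where $|\nabla\bar\varphi|\geq c$, and it reaches $\Gamma$ in a bounded time $a_*$. This gives (i). Property (ii) holds for any flow, and (iii) follows from Lemma~\ref{lma:exp}.
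\end{proof}

\subsection{Decreasing the time shift}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
Let $\Phi$ and $\gamma$ be as in \eqref{eqn:weight} for the flow $g$. We take $\delta$ small enough that $e^{-c\,d}\leq C\Phi$ for each of the finitely many fixed rates $c$ used below; these rates depend only on the two flows. We will choose, in this order, a large $D$, a small $\eta\leq\frac14$, a large $D_1\geq D_0$, a small $\nu\leq\eta$, and finally $t_*$. Unless indicated, constants do not depend on $\eta,D_1,\nu$.

Put $a_1:=4D_1+a_*$ and $S:=2a_1/\nu+3$. Choose $a(t)$ nonincreasing, with $a=a_1$ on $[t_0,t_0+1]$, $a=a_0$ for $t\geq t_0+S$, $|a'|\leq\nu$, and higher derivatives bounded by absolute constants. Define
\[
P(\xi,t):=\bar u(\xi,t+a(t)),\qquad\Omega:=\{P\geq D\}\subset\Sigma_0\times[t_0,t_1].
\]
By \eqref{eqn:u} and \eqref{eqn:close}, if $D$ is large then on $\{P\geq D/2\}$,
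\begin{equation}\label{eqn:P}
d\geq P/6,\qquad\partial_tP\leq-\tfrac34,\qquad\Box P\leq-\tfrac12,\qquad|\nabla P|\leq C.
\end{equation}
The \emph{displacement} of an equivariant map $F$ is $v:=\bar\xi\circ F-\xi$, wherever this is defined.

\medskip
\noindent\emph{The initial map.} Let $\Pi$ be Sharafutdinov's retraction \cite{Sharafutdinov} of $(\Sigma,h(t_0))$ onto $\{d\geq D_1\}$. It is $1$-Lipschitz and maps $\{d\leq D_1\}$ to $\{d=D_1\}$. Let $\iota:\Sigma_0\to\bar\Sigma_0$ be the identification, and let $\Theta$ be given by Lemma~\ref{lma:Theta} with $s=t_0+4D_1$. Set $G:=\Theta\circ\iota\circ\Pi$.

By \eqref{eqn:close} and Lemma~\ref{lma:rough}(ii), $\iota$ maps $\{d=D_1\}$ into $\{\bar d(\cdot,s)\leq4\}$. So $G$ maps $\{d\leq D_1\}$ into $\Gamma$, and
\[
F_0(q,\vartheta):=(G(q),\vartheta)
\]
is a Lipschitz equivariant map. It has degree $\pm1$ by Lemma~\ref{lma:Theta}(ii). On $\{d\geq D_1\}$ we have $\bar h\leq h_{-\infty}\leq(1+Ce^{-\delta_1d})h$ and $\lambda_\vartheta\leq2/\varphi\leq1+Ce^{-\delta_1d}$. On $\{d<D_1\}$ we have $\lambda_\vartheta=0$. Therefore
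\begin{equation}\label{eqn:Q0}
Q\leq Ce^{-\delta_1\max\{d,D_1\}}\leq Ce^{-\delta_1D_1/2}\Phi\quad\text{at }t=t_0.
\end{equation}
On $\{P\geq D/2\}$ we have $d>D_1$, again by \eqref{eqn:close} and Lemma~\ref{lma:rough}(ii). So Lemma~\ref{lma:Theta} gives
\begin{equation}\label{eqn:v0}
|v|\leq Ce^{-cP}\ \text{ on }\{P\geq D/2\},\qquad\bar\varphi\circ F_0\leq2-c(D)\ \text{ off }\Omega .
\end{equation}
Center-of-mass mollification \cite{Karcher} at a small scale makes $F_0$ smooth and keeps it equivariant. Since $M$ is compact, \eqref{eqn:Q0} and \eqref{eqn:v0} survive with slightly worse constants.

Run the harmonic map heat flow from $F_0$. We work on the maximal subinterval of $[t_0,t_1]$, starting at $t_0$, on which
\begin{equation}\label{eqn:boot}
Q\leq\eta\Phi\ \text{ on }M,\qquad v\text{ is defined and }|v|\leq1\ \text{ on }\Omega .
\end{equation}
For $D$ and $D_1$ large, these hold strictly at $t_0$. We will improve both bounds. Since $|dF|$ is bounded, the usual interior estimates bound all derivatives of $F$ for $t\geq t_0+1$, and give $|\partial_tF|\leq C(1+(t-t_0)^{-1/2})$.

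\begin{claim}\label{claim:v}
If $D$ is large, then $|v|\leq\frac12e^{-\beta(P-D)}$ on $\Omega$ for some $\beta>0$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:v}]
Here the constants do not depend on $D$. Let $\Omega':=\{P\geq(1-\theta)D\}$, where $\theta\in(0,\frac12)$. Take $(\xi,t)\in\Omega'\setminus\Omega$ and go back in time with $\xi$ fixed. By \eqref{eqn:P}, we reach $\Omega$ or the initial slice within time $2\theta D$, and there $|v|\leq1$. As long as the image point has depth at least $4$, we have $|\partial_tv|\leq C|\partial_tF|$, and so $|v|\leq C(1+\theta D)$. Fix $\theta$ so that this is at most $D/16$ for large $D$. Since $P$ is $4$-Lipschitz in $\xi$, the image point has $P(\xi+v,t)\geq P(\xi,t)/2$. In particular it does stay deep.

By Lemma~\ref{lma:exp}, it follows that on $\Omega'$,
\[
|\Box v|\leq C|\nabla^2\bar\xi|\circ F+|\Delta\xi|\leq Ce^{-cP}.
\]
For small $\beta$, \eqref{eqn:P} gives $\Box e^{-\beta P}\geq\frac\beta4e^{-\beta P}$. Using \eqref{eqn:v0} and the bound $|v|\leq D$ on the lateral boundary, the maximum principle yields
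\[
|v|\leq De^{-\beta(P-(1-\theta)D)}\quad\text{on }\Omega'.
\]
The claim follows once $De^{-\beta\theta D}\leq\frac12$.
\end{proof}

We now fix $D$. By \eqref{eqn:close} and Lemma~\ref{lma:rough}(ii), we have $d\leq C(P+a_1)$ on $\Omega$ and $d\leq Ca_1$ off $\Omega$. Also $\bar R\circ F\leq Ce^{-cP}$ on $\Omega$. Hence $\bar R\circ F\leq C(a_1)\Phi$ on $M$. We require $\nu$ to be so small that
\begin{equation}\label{eqn:nu}
|a'|\,\bar R\circ F\leq\frac{\gamma\eta}{16}\Phi .
\end{equation}

\begin{claim}\label{claim:collar}
There is $c_1>0$ such that, if $\eta$ is small, then $\bar\varphi^2\circ F\leq4-c_1$ off $\Omega$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:collar}]
On $\{P=D\}$ the image of $F$ has depth at most $CD$. By \eqref{eqn:near} and \eqref{eqn:v0}, there is $c_1$ such that $\bar\varphi^2\circ F\leq4-2c_1$ on the parabolic boundary of the complement of $\Omega$. By \eqref{eqn:phiF}, \eqref{eqn:boot} and \eqref{eqn:nu}, we have $\Box(\bar\varphi^2\circ F)\leq C\eta\Phi$. So \eqref{eqn:weight} and the maximum principle give $\bar\varphi^2\circ F\leq4-2c_1+C\eta\Phi$ off $\Omega$.
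\end{proof}

The next claim is where the positivity of $a_0$ enters.

\begin{claim}\label{claim:strict}
For each $D_2$ there is $\mu>0$ such that, if $\eta$ is small and $t_*+a_1$ is sufficiently negative, then $\lambda_\vartheta\leq1-\mu$ wherever $t\geq t_0+1$ and $\bar d\circ F\leq D_2$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:strict}]
Suppose not. Then there are solutions as above with $\eta_i\to0$, and points $(q_i,t_i)$ with $\bar d\circ F_i\leq D_2$ and $\lambda_\vartheta\to1$, where the times in both flows tend to $-\infty$. By \eqref{eqn:near} we have $\bar\varphi\circ F_i\leq2-c$ at these points. So $\varphi(q_i,t_i)\leq2-c/2$, and $d(q_i,t_i)$ is bounded.

In the limit we obtain an equivariant harmonic map heat flow $F:M_\infty\to\bar M_\infty$ between edge limits, for $t\in(-1,0]$. It has $a'=0$ and $\alpha\geq0$, and $\alpha(X,X)=0$ at one point at time $0$. By \eqref{eqn:alpha}, $\Box\alpha\geq0$.

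We restrict $\alpha$ to the parallel bundle $E$ of Lemma~\ref{lma:limit}. The strong maximum principle for the smallest eigenvalue shows that $\alpha|_E$ has a nontrivial kernel everywhere. On any open set where its rank is constant, this kernel is parallel; see \cite[Lemma 8.2]{Hamilton86}. A proper nonzero parallel subbundle of $E$ would give planes of zero curvature in $E$. So $\alpha|_E$ vanishes on these open sets, which are dense. Hence $\alpha|_E\equiv0$, and in particular
\begin{equation}\label{eqn:eqphi}
\bar\varphi\circ F=\varphi .
\end{equation}

For $e\in E$, both terms in \eqref{eqn:alpha} now vanish. The first shows that $dF|_E$ is parallel. The second, with $e=X$, shows that $\bar e_k\in\bar E^\perp$ whenever $\lambda_k<1$. So every $\bar e\in\bar E$ equals $dF(e)$ for some vector $e$. As $dF|_E$ is parallel, it intertwines the curvature tensors, and
\[
\overline{\Rm}(\bar e,\bar X)\bar X=dF\big(\Rm(e,X)X\big)\in dF(E).
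\]
The map $\bar e\mapsto\overline{\Rm}(\bar e,\bar X)\bar X$ is invertible on $\bar E\cap\bar X^\perp$. We conclude that $\bar E\subset dF(E)$. A shortest geodesic from $F(q)$ to the edge is tangent to $\bar E$. It is therefore the image of a geodesic from $q$ of the same length, and this geodesic ends on the edge by \eqref{eqn:eqphi}. Hence
\begin{equation}\label{eqn:eqd}
\bar d\circ F\geq d .
\end{equation}

Choose $q'\in M_\infty$ of large depth $D_3$ at time $0$, and points $q_i'\to q'$. If $(q_i',t_i)\notin\Omega$ for infinitely many $i$, then Claim~\ref{claim:collar} contradicts \eqref{eqn:eqphi}, because $\varphi^2(q')\geq4-C/D_3$. So $(q'_i,t_i)\in\Omega$ for large $i$. By \eqref{eqn:eqd} we have $P\geq cD_3$ there, and Claim~\ref{claim:v} gives $|v|\leq a_0/16$ if $D_3$ is large. At these points, Lemma~\ref{lma:rough}(ii) and \eqref{eqn:close} yield
\[
\bar d\circ F_i\leq\bar d(\xi,t_i+a)+\frac{a_0}{16}\leq\bar d(\xi,t_i)-\frac{a_0}4+\frac{a_0}{16}\leq d(\xi,t_i)-\frac{a_0}8 .
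\]
This contradicts \eqref{eqn:eqd}.
\end{proof}

It remains to improve the bound on $Q$. We show that where $Q>0$ and $t\geq t_0+1$,
\begin{equation}\label{eqn:Qgood}
\Box Q\leq\gamma Q+4|a'|\,\bar R\circ F .
\end{equation}
If $\overline{\Ric}(\bar e_1,\bar e_1)\leq\gamma/4$, this follows from \eqref{eqn:Q} and $\lambda_k^2-1\leq Q\leq1$. Otherwise $\bar d\circ F\leq D_2$ for some $D_2=D_2(\gamma)$, and Claim~\ref{claim:strict} gives $\lambda_\vartheta\leq1-\mu$. Then $\bar e_1\perp\bar X$, and $\bar K(\bar e_1,\bar X)\geq\kappa$ by Corollary~\ref{cor:pinch}. So the sum in \eqref{eqn:Q} is at most $C\eta-\mu\kappa$. We fix $\eta$ so that this is negative, and \eqref{eqn:Qgood} follows.

On $[t_0,t_0+1]$ we have $\Box Q\leq CQ$ where $Q>0$. By \eqref{eqn:Q0}, we can fix $D_1$ so that $Q\leq\frac\eta4\Phi$ on this interval. We then fix $\nu$ and $t_*$. By \eqref{eqn:weight} and \eqref{eqn:nu}, the function $\frac\eta4\Phi$ is a supersolution of \eqref{eqn:Qgood}, so $Q\leq\frac\eta4\Phi$ persists. Together with Claim~\ref{claim:v}, this shows that the flow exists and satisfies \eqref{eqn:boot} up to time $t_1$.

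For $t\geq t_0+S$ we have $a'=0$, and $\frac\eta4e^{-\gamma(t-t_0-S)}\Phi$ is a supersolution of \eqref{eqn:Qgood}. Thus $F_{t_1}$ is the required map.
\end{proof}

Once the Lipschitz constant is close to $1$, a rescaling carries the comparison forward.

\begin{lma}\label{lma:forward}
Let $F:(M,g(t_1))\to(M,\bar g(s_1))$ be smooth, of degree $\pm1$, with $|dF|^2\leq\Lambda$. Put $s(t):=s_1+\Lambda(t-t_1)$. Then the harmonic map heat flow
\[
F_t:(M,g(t))\to(M,\Lambda^{-1}\bar g(s(t)))
\]
starting from $F$ exists and is $1$-Lipschitz as long as $t<T$ and $s(t)<\bar T$. If $T=\bar T=0$, then $s_1\geq\Lambda t_1$.
\end{lma}

\begin{proof}
The target is a Ricci flow with nonnegative curvature, so \eqref{eqn:Q} preserves $Q\leq0$. Each $F_t$ is onto, hence $\Vol(g(t))\geq\Lambda^{-n/2}\Vol(\bar g(s(t)))$. On $\mathbb S^n$, the strong maximum principle makes the curvature operator positive. So $g(t)$ shrinks to a round point as $t\to T$ \cite{BohmWilking}, and its volume tends to zero. If $T=\bar T=0$, this forces $s(0)\geq0$.
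\end{proof}

\section{Location of the edge by volume and total scalar curvature}

For Theorem~\ref{thm:round} we must verify \eqref{eqn:close} on long time intervals. We do this with the identity \eqref{eqn:VW}. For the symmetric flows in \cite{BLT,BBLL}, an area estimate plays a similar role.

Let $g$ be asymptotically round and put $r(t):=d(q_0,t)$. By \eqref{eqn:round} and Lemma~\ref{lma:rough}, $r$ is comparable to $|t|$. So $q_0\in\Sigma_0$, and we choose the marking with $\xi(q_0)=0$. Let $\omega_m$ be the volume of the unit ball in $\R^m$.

\begin{lma}\label{lma:radius}
We have $d(\xi,t)\geq r(t)-|\xi|$, and where $d\geq4$,
\begin{equation}\label{eqn:dround}
d(\xi,t)\leq r(t)-|\xi|+\e(t)+Ce^{-\delta_1d}.
\end{equation}
Moreover, as $t\to-\infty$, the function $\rho:=(V/4\pi\omega_m)^{1/m}$ satisfies
\begin{equation}\label{eqn:rho}
\rho=r-2\log2+o(1),\qquad\rho'=-1+O(|t|^{-1/2}).
\end{equation}
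\end{lma}

\begin{proof}
The lower bound follows from $h\leq h_{-\infty}$. Let $\sigma$ be a shortest geodesic from a point $q$ to $q_0$. By \eqref{eqn:round} and the triangle inequality,
\begin{equation}\label{eqn:along}
d(\sigma(s),t)\geq d(q,t)+s-\e(t).
\end{equation}
If $d(q,t)\geq4$, then $\sigma$ stays in the convex set $\{d\geq4\}$. By \eqref{eqn:along} and Lemma~\ref{lma:exp}, its Euclidean length exceeds its $h$-length by at most $Ce^{-\delta_1d(q,t)}$. Now \eqref{eqn:round} gives \eqref{eqn:dround}.

\begin{claim}\label{claim:cigar}
As $t\to-\infty$, $\varphi-2\tanh(d/2)\to0$ uniformly on each set $\{d\leq D\}$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:cigar}]
Consider an edge limit based at points of $\Gamma$. By \eqref{eqn:along}, its base contains a ray $\sigma$ with $d(\sigma(s))=s$. This ray and its reflection form a line in a mirror. By the splitting theorem, $h=ds^2+h'$ with $s=d$. The complete metric $h'$ is flat, because the curvature decays in $s$. The bounded concave function $\varphi$ is constant on each slice.

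So the positively curved factor in Lemma~\ref{lma:limit} is an eternal flow on $\R^2$ with bounded curvature and bounded circumference at infinity. By Daskalopoulos and Sesum \cite{DS}, it is a cigar. Since $\varphi\to2$ at infinity, $\varphi=2\tanh(s/2)$.
\end{proof}

Let $A(s)$ be the area of $\{d=s\}\subset\Sigma$. It is nonincreasing since $d$ is concave, and $A(0)=|\Gamma|$. Put $s_0:=2\delta_1^{-1}\log r$. By \eqref{eqn:dround} and Lemma~\ref{lma:exp},
\begin{equation}\label{eqn:deepvol}
|\{d\geq s\}|=\omega_m(r-s+o(1))^m\quad\text{for }s_0\leq s\leq s_0+\sqrt r .
\end{equation}
Averaging $A$ over this interval gives $A(s)\geq m\omega_mr^{m-1}(1-Cr^{-1/2})$ for $s\leq s_0$.

For the upper bound, contract $\Sigma$ toward $q_0$ along shortest geodesics by the factor $1-s/r$. By concavity the image lies in $\{d\geq s\}$. By volume comparison it has volume at least $(1-s/r)^m|\Sigma|$. Letting $s\to0$, we get $|\Gamma|\leq m|\Sigma|/r$. Also $|\Sigma|\leq\omega_m(r+\e)^m$, because $\Sigma$ lies within distance $r+\e$ of $q_0$. Hence
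\begin{equation}\label{eqn:A}
A(s)=m\omega_mr^{m-1}\big(1+O(r^{-1/2})\big)\quad\text{for }0\leq s\leq s_0 .
\end{equation}

From \eqref{eqn:deepvol} and \eqref{eqn:A} we obtain $|\Sigma|=\omega_mr^m+o(r^{m-1})$. By Claim~\ref{claim:cigar}, \eqref{eqn:A} and the exponential decay of $2-\varphi$,
\[
\frac1{m\omega_mr^{m-1}}\int_\Sigma(2-\varphi)\,d\mathrm{vol}_h\to\int_0^\infty\big(2-2\tanh(s/2)\big)\,ds=4\log2 .
\]
Since $V=2\pi\int_\Sigma\varphi$, the first formula in \eqref{eqn:rho} follows. Petrunin's estimate on a mirror gives $\int_\Sigma R_h\leq Cr^{m-2}$. So \eqref{eqn:VW} and \eqref{eqn:A} yield
\[
-V'=W=4\pi m\omega_mr^{m-1}\big(1+O(r^{-1/2})\big),
\]
which is the second formula.
\end{proof}

We can now prove the two theorems.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $a_0=1/j$. The hypothesis gives \eqref{eqn:close} at all times, with $b=0$ and some $D_0$. Choose $t_1=t_{1,j}\leq-j$ for which Proposition~\ref{prop:compare} applies. Taking $t_0$ very negative, we get a map with $|dF|^2\leq\Lambda_j$, where $0\leq(\Lambda_j-1)|t_{1,j}|\leq1/j$.

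Continue these maps by Lemma~\ref{lma:forward}. The functions $s_j(t)$ converge to $t$ locally uniformly. By interior estimates, a subsequence converges to a harmonic map heat flow
\[
F_t:(M,g(t))\to(M,\bar g(t)),\qquad t<\min\{T,\bar T\},
\]
which is $1$-Lipschitz and has degree $\pm1$. Thus $\Vol(g(t))\geq\Vol(\bar g(t))$. Exchanging the two flows gives equality.

It follows that all singular values of $dF_t$ equal $1$, so $F_t$ is an isometry. Isometries are harmonic, so $F_t$ does not depend on $t$. Finally $T=\bar T$ by maximality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Let $g$ and $\bar g$ be asymptotically round, and translate time so that $T=\bar T=0$. For $t_0\ll0$, define $b=b(t_0)$ by $\bar\rho(t_0+b)=\rho(t_0)$, and put $t_1:=t_0+|t_0|^{1/4}$. By \eqref{eqn:rho}, $t_0+b$ is comparable to $t_0$, and
\[
\sup_{t\in[t_0,t_1]}|r(t)-\bar r(t+b)|\to0\quad\text{as }t_0\to-\infty .
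\]

Fix $a_0\in(0,1]$. By Lemma~\ref{lma:radius}, there is $D_0$ such that \eqref{eqn:close} holds on $[t_0,t_1]$ for all sufficiently negative $t_0$. Proposition~\ref{prop:compare} gives a map with $|dF|^2\leq\Lambda:=1+e^{-\gamma(|t_0|^{1/4}-S)}$. By Lemma~\ref{lma:forward},
\[
b+a_0\geq-(\Lambda-1)|t_1|,
\]
and the right side tends to zero. Exchanging the two flows gives the same conclusion for $-b$. Since $a_0$ is arbitrary, $b(t_0)\to0$ as $t_0\to-\infty$.

By \eqref{eqn:rho}, we conclude that $r(t)-\bar r(t)\to0$. Lemma~\ref{lma:radius} now shows that the hypothesis of Theorem~\ref{thm:main} holds, so the two flows are isometric.
\end{proof}

\end{document}
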